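\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\injrad}{InjRad}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

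\title[Eigenvalues of large multiplicity on hyperbolic surfaces]
{Eigenvalues of large multiplicity \\ on hyperbolic surfaces of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct compact hyperbolic surfaces of genus $g \to \infty$ on which $\frac14$ is a Laplace
  eigenvalue of multiplicity at least $c\,g^{2/3}/\log g$. Earlier constructions reach the order
  $\sqrt g$. More generally, every compact arithmetic surface has covers on which a fixed eigenvalue has
  such a multiplicity. Our examples converge to the hyperbolic plane in the sense of Benjamini--Schramm
  and have a uniform spectral gap. If Selberg's eigenvalue conjecture holds, then $\frac14$ is their
  first eigenvalue, and the order of growth predicted by Colin de Verdi\`ere for its multiplicity is
  wrong by a power of the genus, even in constant curvature.
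\end{abstract}

\maketitle

\section{Introduction and main results}

By a hyperbolic surface we mean a compact quotient $X = \Gamma \backslash \Hyp$ of the hyperbolic plane by
a torsion-free Fuchsian group. Its genus is denoted by $g$, so that its area is $4\pi(g-1)$. We write
$0 = \lambda_0 < \lambda_1 \leq \dots$ for the eigenvalues of the Laplacian, $m_X(\lambda)$ for the
multiplicity of $\lambda$, and $N_X(a,b)$ for the number of eigenvalues in $[a,b]$.

The positive constants $c$ and $C$, and those implied by $\bigO$, may change from line to line. In our
results they depend on arithmetic data fixed once and for all, and never on the genus or the eigenvalue.

\subsection{Multiplicities on a hyperbolic surface}

How large can $m_X(\lambda)$ be in terms of $g$? The following is known.
\begin{itemize}
\item After work of Cheng \cite{cheng} and Besson \cite{besson}, S\'evennec \cite{sevennec} proved that
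  $m_X(\lambda_1) \leq 2g+3$ for any Riemannian metric. For hyperbolic metrics, the multiplicity of
  $\lambda_1$ is $o(g)$ when the injectivity radius is bounded below \cite{LM}, or when there are few
  short geodesics \cite{HWZ}.
\item Monk \cite{monk} proved that a typical surface for the Weil--Petersson measure satisfies
  \begin{equation}
    \label{eq:monk}
    m_X(\lambda) = \bigO\Big(g \sqrt{\tfrac{1+\lambda}{\log g}}\Big),
    \qquad N_X\big(0,\tfrac14\big) = \bigO\big(g (\log g)^{-3/4}\big).
  \end{equation}
  Her argument applies to any surface which is close enough to $\Hyp$ in the Benjamini--Schramm sense.
  For random surfaces, He, Sun and Wu \cite{HSW} have since shown that the expectation of
  $N_X(0,\frac14)$ stays bounded.
\item Burger and Colbois \cite{BC}, and Colbois and Colin de Verdi\`ere \cite{CC}, built hyperbolic
  surfaces for which $m_X(\lambda_1)$ has order $\sqrt g$.
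\item Colin de Verdi\`ere \cite{CdV} conjectured an exact value, asymptotic to $\sqrt{12g}$, for the
  maximum of $m_X(\lambda_1)$ over all Riemannian metrics. Fortier Bourque, Gruda-Mediavilla, Petri and
  Pineault \cite{FGPP} disproved it in genus $10$, $17$ and $37$. They ask whether the bound
  $\bigO(\sqrt g)$ is nevertheless true.
\end{itemize}

To our knowledge, no sequence of hyperbolic surfaces has been exhibited on which any eigenvalue, first or
not, has multiplicity of larger order than $\sqrt g$. Both usual methods stop there. An isometry group has
at most $168(g-1)$ elements, so its irreducible representations have dimension $\bigO(\sqrt g)$. Making $m$
eigenvalues coincide by a transverse deformation takes about $m^2/2$ parameters, and only $6g-6$ are
available. As observed in \cite{FGPP}, going further by symmetry requires a mechanism which forces many
large representations into one eigenspace. The purpose of this article is to provide one.

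\subsection{Congruence surfaces of high genus}

Let $F$ be a totally real number field of degree $d$, with ring of integers $\fo_F$. Let $B$ be a
quaternion division algebra over $F$ which is split at exactly one real place $v_0$, and let $\Sigma$ be
the finite set of primes at which it ramifies. We fix a maximal order $\Lambda \subset B$ and an
isomorphism $B_{v_0} \simeq \mathrm M_2(\R)$. For a non-zero ideal $\fa \subset \fo_F$, of norm
$\Nm\fa$, we set
\[
  \Gamma(\fa) = \{\gamma \in \Lambda : \nrd \gamma = 1, \ \gamma - 1 \in \fa\Lambda\} \subset \SL_2(\R),
  \qquad X(\fa) = \Gamma(\fa) \backslash \Hyp .
\]
These quotients are compact, and we call them \emph{congruence surfaces}. A hyperbolic surface is
\emph{arithmetic} if it has a finite cover in common with one of them, for some $F$ and $B$. See
\cite{voight} for background.

\subsection{Geometry of congruence surfaces}

The following estimate goes back to Buser and Sarnak \cite{BS} and to Katz, Schaps and Vishne \cite{KSV}.

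\begin{prop}
  \label{prop:geometry}
  Fix an ideal $\fn$ with $\Nm\fn > 2^d$. For any ideal $\fq$ prime to $\fn$ and to $\Sigma$, the
  quotient $X(\fn\fq)$ is a hyperbolic surface, its genus satisfies $g \leq C \, \Nm\fq^3$, and
  \[
    \injrad X(\fn\fq) \geq 2 \log \Nm\fq \geq \tfrac23 \log g - C .
  \]
\end{prop}

Thus $X(\fn\fq)$ converges to $\Hyp$ in the Benjamini--Schramm sense as $\Nm\fq \to \infty$. For large
$\Nm\fq$ it satisfies the geometric assumptions \cite[Corollary 3]{monk} from which \eqref{eq:monk} is
derived. It is also known that $\lambda_1 \geq \frac{975}{4096}$ on every congruence surface
\cite{KS,BB}; we recall why in Section~\ref{sec:coro}.

\subsection{Spectrum of congruence surfaces}

\subsubsection*{Large multiplicities}

Our main result is unconditional.

\begin{theo}
  \label{theo:main}
  For any $F$, $B$ and $\Lambda$ as above, there exist a real number $r_0$, congruence surfaces $X_n$ of
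  genus $g_n \to \infty$, and numbers $0 < \delta_n \leq 10/\log g_n$, such that
  $\injrad X_n \geq \frac23 \log g_n - C$ and
  \begin{equation}
    \label{eq:main}
    m_{X_n}\Big(\frac14 + (r_0 + j\delta_n)^2\Big) \geq c \, \frac{g_n^{2/3}}{\log g_n}
    \qquad \text{for every } j \in \Z .
  \end{equation}
  If $F = \Q$, then $r_0 = 0$, so that $m_{X_n}(\frac14) \geq c\, g_n^{2/3}/\log g_n$.
\end{theo}

The examples are quite concrete. If $F = \Q$ and $\Sigma = \{2,3\}$, the levels can be taken to be a fixed
integer times a Fibonacci number, with indices running through an arithmetic progression. If
$\Gamma(\fo_F)/\{\pm1\}$ is the $(2,3,7)$ triangle group, the $X_n$ are Hurwitz surfaces.

\begin{coro}
  \label{coro:arithmetic}
  For any arithmetic hyperbolic surface $X$, there exist $\lambda \geq \frac14$ and finite covers of $X$,
  of genus $g \to \infty$, on which $\lambda$ has multiplicity at least $c\,g^{2/3}/\log g$.
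\end{coro}

\subsubsection*{The first eigenvalue}

Selberg's conjecture \cite{selberg} asserts that Maass cusp forms for congruence subgroups of $\SL_2(\Z)$
have eigenvalue at least $\frac14$.

\begin{coro}
  \label{coro:first}
  Let $F = \Q$. The surfaces of Theorem~\ref{theo:main} satisfy
  $\frac{975}{4096} \leq \lambda_1(X_n) \leq \frac14$. If Selberg's conjecture holds, then
  \[
    \lambda_1(X_n) = \frac14 \qquad \text{and} \qquad
    m_{X_n}(\lambda_1) \geq c \, \frac{g_n^{2/3}}{\log g_n} \cdot
  \]
\end{coro}

So Selberg's conjecture and the asymptotic form of Colin de Verdi\`ere's conjecture cannot both be true.
Even a bound $m_X(\lambda_1) = \bigO(g^{2/3-\varepsilon})$ for hyperbolic metrics alone would disprove
Selberg's conjecture.

\subsubsection*{Counting functions and eigenfunctions}

As in \cite{monk}, define the remainder $R(X,a,b)$ by
\[
  \frac{N_X(a,b)}{4\pi(g-1)}
  = \frac{1}{4\pi} \int_{[a,b] \cap [\frac14,\infty)}
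  \tanh\Big(\pi \sqrt{\lambda - \tfrac14}\Big) \, \mathrm d\lambda + R(X,a,b).
\]

\begin{coro}
  \label{coro:weyl}
  For any $r \geq 0$ and any $n$, there exists $\lambda \geq \frac14$ with
  $|(\lambda - \frac14)^{1/2} - r| \leq 5/\log g_n$, and an $L^2$-normalized eigenfunction $\varphi$ on
  $X_n$ of eigenvalue $\lambda$, such that
  \[
    R(X_n,\lambda,\lambda) \geq \frac{c}{g_n^{1/3} \log g_n},
    \qquad \|\varphi\|_\infty \geq \frac{c}{g_n^{1/6} \sqrt{\log g_n}} \cdot
  \]
\end{coro}

This limits what can be deduced from Benjamini--Schramm convergence and a spectral gap. These two
properties do not exclude $g^{2/3-o(1)}$ eigenvalues in $[0,\frac14]$, although a random surface has
$\bigO(1)$ on average. Nor do they force sup-norms to be near the smallest possible order $g^{-1/2}$.

\subsubsection*{The method}

The eigenfunctions we count are the dihedral forms discovered by Maass \cite{maass}, moved to a compact
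surface by the Jacquet--Langlands correspondence. They are attached to characters of a quadratic extension
of $F$, and their eigenvalue only depends on the archimedean part of the character.

It is classical that a small fundamental unit yields a large class number \cite{MW}, and hence many such
forms. For class characters, this only gives about the square root of the area. The gain here comes from
working at a principal level $q$ modulo which a fixed unit has order $\bigO(\log q)$. Up to twisting, there
are then about $q/\log q$ characters. Each of them contributes about $q$ eigenfunctions, and the genus is
about $q^3$. Among related results, Humphries \cite{humphries} obtains unbounded multiplicities for
newforms by twisting, and Schmutz Schaller \cite{schmutz} uses large class numbers to produce high
multiplicities in the length spectrum.

\subsubsection*{Perspectives}

We have not been able to remove Selberg's conjecture from Corollary~\ref{coro:first}, so the question of
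\cite{FGPP} on $\lambda_1$ is answered here only conditionally. It would suffice to know that
$\lambda_1(X_n) \geq \frac14$ for infinitely many $n$. We also expect that
Corollary~\ref{coro:arithmetic} characterizes arithmetic surfaces.

\begin{conj}
  Let $X$ be a non-arithmetic hyperbolic surface and $\lambda, \varepsilon > 0$. On the covers of $X$ of
  genus $g$, the multiplicity of $\lambda$ is $\bigO_{X,\lambda,\varepsilon}(g^{1/2+\varepsilon})$.
\end{conj}

\subsection*{Organization of the paper}

Section~\ref{sec:geometry} contains the short proof of Proposition~\ref{prop:geometry}.
Theorem~\ref{theo:main} is proved in Section~\ref{sec:main}, and its corollaries in
Section~\ref{sec:coro}.

\section{Benjamini--Schramm convergence of congruence surfaces}
\label{sec:geometry}

\begin{proof}[Proof of Proposition~\ref{prop:geometry}]
  Let $\fa = \fn\fq$, and let $\gamma = 1 + x \in \Gamma(\fa)$ with $x \neq 0$. Expanding
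  $\nrd \gamma = 1$ gives
  \[
    \trd \gamma - 2 = \trd x = - \nrd x .
  \]
  This is an element of $\fa^2$, and it is non-zero because $B$ is a division algebra. At each real place
  other than $v_0$, $\gamma$ is a Hamilton quaternion of norm $1$, so $|\trd\gamma - 2| \leq 4$. At $v_0$
  we therefore have
  \[
    |\trd \gamma - 2| \geq 4^{1-d} \, \Nm\fa^2 > 4 \, \Nm\fq^2,
  \]
  and hence $|\trd \gamma| > 2\,\Nm\fq^2 \geq 2$. Thus $\gamma$ is hyperbolic, and $X(\fa)$ is a surface.
  The translation length $\ell$ of $\gamma$ satisfies
  $e^{\ell/2} \geq \cosh(\ell/2) = \frac12|\trd\gamma| > \Nm\fq^2$. This gives
  $\injrad X(\fa) \geq 2 \log \Nm\fq$.

  Since $\fq$ is prime to $\fn$ and $\Sigma$, reduction modulo $\fq$ embeds $\Gamma(\fn)/\Gamma(\fn\fq)$
  in $\SL_2(\fo_F/\fq)$. The cover $X(\fn\fq) \to X(\fn)$ thus has degree at most $\Nm\fq^3$, which bounds
  the genus.
\end{proof}

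\section{Proof of Theorem~\ref{theo:main}}
\label{sec:main}

\subsection{Automorphic forms and sketch of the proof}
\label{sec:tools}

\subsubsection*{Ray class numbers}

Let $L$ be $F$ or a finite extension of $F$, and let $\fq \subset \fo_F$ be a non-zero ideal. We denote by
$V_L(\fq)$ the group of elements of $\widehat\fo_L^\times$ congruent to $1$ modulo $\fq$, and by
$E_L(\fq) = \fo_L^\times \cap V_L(\fq)$ the corresponding group of units. If $h_L$ is the class number of
$L$, then
\begin{equation}
  \label{eq:ray}
  h_L(\fq) := [\A_L^\times : L^\times L_\infty^\times V_L(\fq)]
  = h_L \, \frac{\# (\fo_L/\fq\fo_L)^\times}{[\fo_L^\times : E_L(\fq)]} \cdot
\end{equation}
A Hecke character of $L$ is a continuous unitary character of $\A_L^\times/L^\times$.

\subsubsection*{Two classical theorems}

The first is \cite[\S 12]{JL}; see also \cite[\S 7]{gelbart}. Its last assertion holds because the base
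change of $\pi(\chi)$ to $K$ is $\chi \boxplus \chi^\sigma$ \cite[Chapter 3]{AC}.

\begin{theo}[Automorphic induction]
  \label{theo:AI}
  Let $K/F$ be a quadratic extension, with involution $\sigma$ and quadratic character $\omega$. To each
  Hecke character $\chi \neq \chi^\sigma$ of $K$ is attached a cuspidal representation
  $\pi(\chi) = \bigotimes_v \pi_v$ of $\GL_2(\A_F)$, of central character $\omega \chi|_{\A_F^\times}$.
  The component $\pi_v$ only depends on the restriction $\chi_v$ of $\chi$ to $(K \otimes F_v)^\times$,
  and the following hold.
  \begin{enumerate}
  \item If $v$ splits in $K$, then $\pi_v$ is the principal series induced from the two components of
    $\chi_v$.
  \item If $v$ does not split, multiplying $\chi_v$ by $|\Nm_{K/F}(\cdot)|_v^{it}$ twists $\pi_v$ by
    $|\det|_v^{it}$, and $\pi_v$ is in the discrete series when $\chi_v \neq \chi_v^\sigma$. If $v$ is
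    real and $\chi_v(z) = z/|z|$, it is the discrete series of weight $2$ with trivial central character.
  \item If $\fp$ is unramified in $K$ and $\chi_\fp$ is trivial on the units congruent to $1$ modulo
    $\fp^e$, where $e \geq 0$, then the conductor of $\pi_\fp$ divides $\fp^{2e}$.
  \item If $\pi(\chi') \simeq \pi(\chi)$, then $\chi' \in \{\chi, \chi^\sigma\}$.
  \end{enumerate}
\end{theo}

The second is \cite[\S\S 14--16]{JL}; see also \cite[\S 10]{gelbart}.

\begin{theo}[Jacquet--Langlands correspondence]
  \label{theo:JL}
  There is a bijection $\pi \mapsto \pi'$ from the cuspidal representations of $\GL_2(\A_F)$ which are in
  the discrete series at all places where $B$ ramifies, onto the infinite-dimensional automorphic
  representations of $B_\A^\times$. Where $B$ splits, $\pi'_v \simeq \pi_v$. Where $B$ ramifies, $\pi'_v$
  is determined by $\pi_v$, compatibly with twists by characters. At a ramified real place, the discrete
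  series of weight $2$ with trivial central character corresponds to the trivial representation.
\end{theo}

\subsubsection*{Adelic surfaces}

Let $B_f$ be the ring of finite adeles of $B$. For $\fp \notin \Sigma$ we identify $\Lambda_\fp$ with the
$2 \times 2$ matrices over $\fo_\fp$, the completion of $\fo_F$. Let $U(\fa)$ be the group of elements of
$\widehat\Lambda^\times$ congruent to $1$ modulo $\fa$; it is normal in $\widehat\Lambda^\times$. Let
$U_\infty$ be the product of $\R^\times \SO(2) \subset B_{v_0}^\times$ and of the groups $B_v^\times$ at
the other real places. We set
\[
  Y(\fa) = B^\times \backslash B_\A^\times / U_\infty U(\fa)
  = B_+^\times \backslash \big(\Hyp \times B_f^\times/U(\fa)\big),
\]
where $B_+^\times$ consists of the elements of totally positive reduced norm.

This space is the disjoint union of the orbifolds $(B_+^\times \cap b\,U(\fa)\,b^{-1}) \backslash \Hyp$,
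where $b$ runs through $B_+^\times \backslash B_f^\times / U(\fa)$. By strong approximation
\cite[Chapter 28]{voight}, the reduced norm induces a bijection
\begin{equation}
  \label{eq:components}
  B_+^\times \backslash B_f^\times / U(\fa) \simeq F_+^\times \backslash \A_{F,f}^\times / \nrd U(\fa).
\end{equation}
We write $m_{Y(\fa)}(\lambda)$ for the sum of the multiplicities of $\lambda$ on the components.

\subsubsection*{Sketch of the proof}

We proceed as follows.
\begin{itemize}
\item Choose an extension $K/F$, and find $h_K(\fq)$ Hecke characters with the same archimedean part
  (Section~\ref{sec:characters}).
\item Show that each of them gives about $\Nm\fq$ eigenfunctions on an adelic surface
  (Section~\ref{sec:fixed}).
\item Pass to a connected surface, losing a factor $h_F(\fq)$ (Section~\ref{sec:connected}).
\item Choose $\fq$ so that $h_K(\fq)/h_F(\fq)$ is about $\Nm\fq/\log\Nm\fq$
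  (Section~\ref{sec:level}).
\end{itemize}

\subsection{The characters}
\label{sec:characters}

By weak approximation, there is a quadratic extension $K/F$ which is split at $v_0$, and non-split at the
other real places and at the primes of $\Sigma$. We fix it, and view it as a subfield of $\R$ through a
place above $v_0$. Then
\[
  K_\infty = \R \times \R \times \C^{d-1},
\]
with coordinates $(x,x',z_1,\dots,z_{d-1})$. The involution $\sigma$ exchanges $x$ and $x'$ and conjugates
each $z_l$.

The unit groups of $K$ and $F$ have ranks $d$ and $d-1$. So there is a unit $\eta$ of infinite order with
$\eta\eta^\sigma = 1$. Its complex coordinates have modulus $1$, and it is not a root of unity, so
$|\eta| \neq 1$. Replacing it by $\eta^{\pm2}$, we may assume that its image in $K_\infty$ is
\[
  (\eta, \eta^{-1}, e^{i\theta_1}, \dots, e^{i\theta_{d-1}}), \qquad \eta > 1 .
\]
No non-trivial power of $\eta$ lies in $F$. Hence $\eta$ and $\fo_F^\times$ generate a subgroup of finite
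index $I$ in $\fo_K^\times$. We define
\[
  r_0 = - \frac{\theta_1 + \dots + \theta_{d-1}}{2 \log \eta},
\]
which is zero when $F = \Q$.

\begin{lemm}
  \label{lemm:base}
  There is a Hecke character $\chi_0$ of $K$ with archimedean part
  \[
    \chi_\infty(x,x',z) = \Big|\frac{x}{x'}\Big|^{ir_0} \prod_{l=1}^{d-1} \frac{z_l}{|z_l|},
  \]
  whose restriction to the units of $K_\fp$ is not $\sigma$-invariant, for each $\fp \in \Sigma$.
\end{lemm}

\begin{proof}
  For $\fp \in \Sigma$, the involution $\sigma$ acts non-trivially on the profinite group of units of
  $K_\fp$. So this group has a character $\psi_\fp \neq \psi_\fp^\sigma$, necessarily of finite order.

  The character $\chi_\infty$ is trivial on $\eta$ by the choice of $r_0$, and on the squares of the units
  of $F$. Therefore $\psi = \chi_\infty \prod_{\fp \in \Sigma} \psi_\fp$ is trivial on a subgroup of finite
  index in $\fo_K^\times$. By Chevalley's theorem \cite{chevalley}, any such subgroup contains $E_K(m)$ for
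  some positive integer $m$, which can be chosen prime to $\Sigma$.

  We view $\psi$ as a character of $W = K_\infty^\times V_K(m)$. It is trivial on
  $K^\times \cap W = E_K(m)$, so it defines a character of $K^\times W/K^\times$. This is an open subgroup
  of finite index in the idele class group, and we let $\chi_0$ be any extension.
\end{proof}

\begin{lemm}
  \label{lemm:twists}
  For any non-zero ideal $\fq \subset \fo_F$, there is a positive number
  $\rho(\fq) \geq 2 \log \Nm\fq - d \log 4$ with the following property. For each
  $s \in \frac{2\pi}{\rho(\fq)}\Z$, there are exactly $h_K(\fq)$ Hecke characters of $K$ which are trivial
  on $V_K(\fq)$ and have archimedean part $|x/x'|^{is}$.
\end{lemm}

\begin{proof}
  The homomorphism $u \mapsto \log|u/u^\sigma|$ vanishes on $\fo_F^\times$ but not at $\eta$. It thus maps
  $\fo_K^\times$, and its finite-index subgroup $E_K(\fq)$, onto infinite cyclic groups. Let $\rho(\fq)$
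  be the positive generator of the image of $E_K(\fq)$.

  For $s$ as in the statement, the character $|x/x'|^{is}$ of $K_\infty^\times V_K(\fq)$ is trivial on
  $E_K(\fq)$. It therefore defines a character of an open subgroup of index $h_K(\fq)$ in the idele class
  group, and this character has $h_K(\fq)$ extensions.

  To bound $\rho = \rho(\fq)$, choose $u \in E_K(\fq)$ such that $w = u/u^\sigma$ has absolute value
  $e^\rho$. Then $w - 1$ is a non-zero element of $\fq\fo_K$, and the complex coordinates of $w$ have
  modulus $1$. Hence
  \[
    \Nm\fq^2 \leq |\Nm_{K/\Q}(w-1)| \leq (e^\rho+1)(e^{-\rho}+1)\,4^{d-1} \leq 4^d e^\rho . \qedhere
  \]
\end{proof}

From now on, $S$ denotes the finite set of primes of $F$ which belong to $\Sigma$, ramify in $K$, or lie
below a prime at which $\chi_0$ is ramified. For $\fp \notin S$ we have $\omega(\fp) = 1$ if $\fp$ is
split, and $\omega(\fp) = -1$ if it is inert.

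\subsection{The eigenfunctions}
\label{sec:fixed}

We first count fixed vectors at a prime dividing the level.

\begin{lemm}
  \label{lemm:local}
  Let $\fp \notin S$ and $e \geq 1$. In the setting of Theorem~\ref{theo:AI}, assume that $\chi_\fp$ is
  trivial on the units congruent to $1$ modulo $\fp^e$. Let $U$ be the kernel of
  $\GL_2(\fo_\fp) \to \GL_2(\fo_\fp/\fp^e)$. Then
  \[
    \dim \pi_\fp^U \geq \Nm\fp^e \Big(1 + \frac{\omega(\fp)}{\Nm\fp}\Big).
  \]
\end{lemm}

\begin{proof}
  Suppose that $\fp$ splits. Then $\pi_\fp$ is a principal series, induced from two characters trivial on
  $1 + \fp^e$. By the Iwasawa decomposition, $\pi_\fp^U$ is the representation of $\GL_2(\fo_\fp/\fp^e)$
  induced from a character of the upper triangular subgroup. Its dimension is
  $\#\mathbb P^1(\fo_\fp/\fp^e) = \Nm\fp^e(1 + \Nm\fp^{-1})$.

  Suppose now that $\fp$ is inert. Let $\varpi$ be a uniformizer, and $\psi$ an additive character of
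  $F_\fp$ trivial on $\fo_\fp$ but not on $\varpi^{-1}\fo_\fp$. We use the Kirillov model of $\pi_\fp$. It
  is a space of functions on $F_\fp^\times$, in which
  $\left(\begin{smallmatrix} a & b \\ 0 & 1\end{smallmatrix}\right)$ sends $\phi$ to
  $y \mapsto \psi(by)\phi(ay)$.

  The conductor of $\pi_\fp$ divides $\fp^{2e}$. By the theory of new vectors \cite{casselman,schmidt},
  there is a vector $\phi$, equal to $1$ on $\fo_\fp^\times$, which is fixed by the matrices
  $\left(\begin{smallmatrix} a & b \\ a' & b'\end{smallmatrix}\right) \in \GL_2(\fo_\fp)$ with
  $a' \in \fp^{2e}$ and $b' \in 1 + \fp^{2e}$. The central character is trivial on $1 + \fp^e$, so the
  last condition can be weakened to $b' \in 1 + \fp^e$.

  If $t = \mathrm{diag}(\varpi^e,1)$, the elements of $t^{-1}Ut$ satisfy these conditions. Hence
  $\pi_\fp(t)\phi$ is fixed by $U$. As $U$ is normal in $\GL_2(\fo_\fp)$, it also fixes the translates
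  \[
    \phi_b(y) = \psi(by)\,\phi(\varpi^e y), \qquad b \in \fo_\fp .
  \]
  For a unit $u$ we have $\phi_b(\varpi^{-e}u) = \psi(\varpi^{-e}bu)$. When $u$ runs through
  representatives of $(\fo_\fp/\fp^e)^\times$, these are distinct characters of the variable $b$, so they
  are linearly independent. The matrix $(\phi_b(\varpi^{-e}u))_{b,u}$ therefore has rank
  $\Nm\fp^e(1 - \Nm\fp^{-1})$, and the $\phi_b$ span a space of at least this dimension.
\end{proof}

\begin{prop}
  \label{prop:adelic}
  There is an ideal $\fn_0$, with prime factors in $S$, such that for any $\fq$ prime to $S$ and any
  $s \in \frac{2\pi}{\rho(\fq)}\Z$,
  \[
    m_{Y(\fn_0\fq)}\Big(\frac14 + (r_0+s)^2\Big)
    \geq \frac12 \, h_K(\fq) \, \Nm\fq \prod_{\fp \mid \fq} \Big(1 + \frac{\omega(\fp)}{\Nm\fp}\Big).
  \]
\end{prop}

\begin{proof}
  Let $\xi$ be one of the characters from Lemma~\ref{lemm:twists}, and $\chi = \chi_0\xi$. At each place
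  $v$ where $B$ ramifies, $K$ is non-split and $\chi_v \neq \chi_v^\sigma$. Indeed, $\chi_v(z) = z/|z|$ if
  $v$ is real, and $\chi_v$ agrees with $\chi_0$ on the units if $v \in \Sigma$. There is at least one such
  place, because $B$ is a division algebra, so $\chi \neq \chi^\sigma$. Theorems~\ref{theo:AI}
  and~\ref{theo:JL} therefore give an automorphic representation $\pi' = \pi(\chi)'$ of $B_\A^\times$. We
  examine it place by place.
  \begin{itemize}
  \item At $v_0$, it is the principal series induced from $(|\cdot|^{ir}, |\cdot|^{-ir})$, where
    $r = r_0 + s$. It has a line fixed by $\R^\times\SO(2)$, on which the Laplacian acts by
    $\frac14 + r^2$.
  \item At the other real places, it is trivial.
  \item At a prime $\fp \notin S$ not dividing $\fq$, it has trivial conductor, and hence a non-zero vector
    fixed by $\Lambda_\fp^\times$.
  \item At a prime dividing $\fq$, Lemma~\ref{lemm:local} applies, with $e$ the exponent of $\fp$ in $\fq$.
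  \item At a prime $\fp \in S$, the character $\xi_\fp$ is unramified. If $\fp$ does not split, then
    $\xi_\fp = |\Nm_{K/F}(\cdot)|_\fp^{it}$ for some real $t$, and its effect on $\pi'_\fp$ is a twist by
    $|\nrd|_\fp^{it}$. If $\fp$ splits, then $\pi'_\fp$ is a principal series, whose restriction to
    $\GL_2(\fo_\fp)$ only depends on the values of $\chi_\fp$ on units. In both cases, the restriction of
    $\pi'_\fp$ to $\Lambda_\fp^\times$ does not depend on $\xi$, $s$ or $\fq$.
  \end{itemize}
  By the last point and smoothness, one ideal $\fn_0$ can be chosen so that $U(\fn_0)$ fixes a non-zero
  vector of $\pi'_\fp$ for all $\fp \in S$ and all $\xi$. The vectors of $\pi'$ fixed by
  $U_\infty U(\fn_0\fq)$ then form a space of dimension at least
  $\Nm\fq \prod_{\fp \mid \fq}(1 + \omega(\fp)/\Nm\fp)$. They are eigenfunctions on $Y(\fn_0\fq)$, of
  eigenvalue $\frac14 + r^2$.

  By Theorem~\ref{theo:AI}(4) and the injectivity of $\pi \mapsto \pi'$, the $h_K(\fq)$ characters $\xi$
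  yield at least $\frac12 h_K(\fq)$ pairwise non-isomorphic irreducible representations. Their sum is
  direct, and the claim follows.
\end{proof}

\subsection{Passing to a connected surface}
\label{sec:connected}

\begin{lemm}
  \label{lemm:connected}
  There is an ideal $\fn$, divisible by the primes of $S$ and of norm greater than $2^d$, such that for any
  $\fq$ prime to $\fn$ and any $\lambda$,
  \[
    m_{Y(\fn_0\fq)}(\lambda) \leq C \, h_F(\fq) \, m_{X(\fn\fq)}(\lambda).
  \]
\end{lemm}

\begin{proof}
  Let $b_1, \dots, b_h$ represent $B_+^\times \backslash B_f^\times / U(\fn_0)$. The intersection of the
  groups $b_i U(\fn_0) b_i^{-1}$ is open, so it contains $U(\fn)$ for some $\fn$. We replace $\fn$ by a
  multiple, of norm greater than $2^d$, which is divisible by the primes of $S$ and by the finitely many
  primes $\fp$ at which some $b_i$ is not in $\Lambda_\fp^\times$.

  Let $\fq$ be prime to $\fn$. At the primes dividing $\fq$, the $b_i$ normalize the principal congruence
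  subgroups, so $U(\fn\fq) \subset b_i U(\fn_0\fq) b_i^{-1}$. Each component of $Y(\fn_0\fq)$ is
  represented by some $b = b_i \kappa$ with $\kappa \in U(\fn_0)$. Since $\kappa$ normalizes
  $U(\fn_0\fq)$, we obtain
  \[
    \Gamma(\fn\fq) \subset B_+^\times \cap U(\fn\fq) \subset B_+^\times \cap b\,U(\fn_0\fq)\,b^{-1}.
  \]
  So $X(\fn\fq)$ covers every component. By pulling back eigenfunctions, the multiplicity of $\lambda$ on
  each component is at most $m_{X(\fn\fq)}(\lambda)$.

  It remains to count the components. At a prime $\fp \mid \fq$, the determinant maps the principal
  congruence subgroup of level $\fp^e$ onto $1 + \fp^e$. Hence $\nrd U(\fn_0\fq)$ is a subgroup of
  $V_F(\fq)$ of index $J = [\widehat\fo_F^\times : \nrd U(\fn_0)]$, which is finite and independent of
  $\fq$. By \eqref{eq:components}, there are at most $2^d J \, h_F(\fq)$ components.
\end{proof}

\subsection{The choice of the level}
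\label{sec:level}

We now look for ideals modulo which $\eta$ has small order.

\begin{lemm}
  \label{lemm:level}
  There are ideals $\fq$, prime to $\fn$ and of arbitrarily large norm, such that
  \[
    \frac{h_K(\fq)}{h_F(\fq)}
    \geq c \, \frac{\Nm\fq}{\log \Nm\fq} \prod_{\fp \mid \fq} \Big(1 - \frac{\omega(\fp)}{\Nm\fp}\Big).
  \]
\end{lemm}

\begin{proof}
  Consider the sequence
  \[
    u_k = \frac{\eta^k - \eta^{-k}}{\eta - \eta^{-1}} \cdot
  \]
  We have $u_0 = 0$, $u_1 = 1$ and $u_{k+1} = (\eta + \eta^\sigma)u_k - u_{k-1}$, so $u_k \in \fo_F$. The
  recurrence is invertible, so the sequence is purely periodic modulo $\fn$, of some period $P$. If
  $k = 1 + mP$, then $u_k \equiv 1$ modulo $\fn$, and $\fq = u_k\fo_F$ is prime to $\fn$.

  At $v_0$ we have $u_k \geq \eta^{k-1}$. The other conjugates of $u_k$ are the numbers
  $\sin(k\theta_l)/\sin\theta_l$. By simultaneous approximation, there are infinitely many $m \geq 1$ for
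  which all the $mP\theta_l$ are so close to $2\pi\Z$ that these numbers are at least $\frac12$. For such
  $m$,
  \[
    \Nm\fq \geq 2^{1-d}\eta^{k-1}.
  \]
  Thus $\Nm\fq \to \infty$, and $k \leq C \log \Nm\fq$ when $m$ is large.

  The identity $\eta^{2k} - 1 = \eta^k(\eta - \eta^{-1})\,u_k$ shows that $\eta$ has order at most $2k$
  modulo $\fq$. Since $\eta$ and $\fo_F^\times$ generate a subgroup of index $I$ in $\fo_K^\times$, it
  follows that
  \[
    [\fo_K^\times : E_K(\fq)] \leq 2kI \, [\fo_F^\times : E_F(\fq)].
  \]
  On the other hand, the primes dividing $\fq$ are unramified in $K$, so
  \[
    \frac{\#(\fo_K/\fq\fo_K)^\times}{\#(\fo_F/\fq)^\times}
    = \Nm\fq \prod_{\fp \mid \fq} \Big(1 - \frac{\omega(\fp)}{\Nm\fp}\Big).
  \]
  We conclude by inserting these two facts in \eqref{eq:ray}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
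  Let $\fq$ run through a sequence given by Lemma~\ref{lemm:level}. Set $X = X(\fn\fq)$ and
  $\delta = 2\pi/\rho(\fq)$, and let $g$ be the genus of $X$. By Proposition~\ref{prop:geometry}, the
  injectivity radius tends to infinity, and hence so does $g$. The same proposition gives
  $\injrad X \geq \frac23 \log g - C$ and $\Nm\fq \geq c\,g^{1/3}$.

  Lemma~\ref{lemm:twists} now gives $\rho(\fq) \geq \frac23 \log g - C$. As $3\pi < 10$, we have
  $\delta \leq 10/\log g$ after discarding finitely many terms of the sequence.

  Let $\lambda = \frac14 + (r_0 + j\delta)^2$ with $j \in \Z$. By Lemma~\ref{lemm:connected},
  Proposition~\ref{prop:adelic} and Lemma~\ref{lemm:level},
  \[
    m_X(\lambda)
    \geq c \, \frac{h_K(\fq)}{h_F(\fq)} \, \Nm\fq
    \prod_{\fp \mid \fq} \Big(1 + \frac{\omega(\fp)}{\Nm\fp}\Big)
    \geq c \, \frac{\Nm\fq^2}{\log \Nm\fq} \prod_{\fp \mid \fq} \Big(1 - \frac{1}{\Nm\fp^2}\Big).
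  \]
  The last product is at least $\zeta_F(2)^{-1}$. The function $x^2/\log x$ is increasing for $x \geq 2$,
  so the bound $\Nm\fq \geq c\,g^{1/3}$ yields \eqref{eq:main}.
\end{proof}

\section{Proof of Corollaries~\ref{coro:arithmetic}, \ref{coro:first} and \ref{coro:weyl}}
\label{sec:coro}

\begin{proof}[Proof of Corollary~\ref{coro:arithmetic}]
  We view all groups in $\mathrm{PSL}_2(\R)$. Write $X = \Gamma \backslash \Hyp$, with $\Gamma$
  commensurable to some $\Gamma(\fo_F)$, and let $X_n = X(\fa_n)$ be given by Theorem~\ref{theo:main}. The
  surface $(\Gamma \cap \Gamma(\fa_n)) \backslash \Hyp$ is a finite cover of $X$. It also covers $X_n$,
  with degree at most $[\Gamma(\fo_F) : \Gamma \cap \Gamma(\fo_F)]$. Its genus is thus between $g_n$ and
  $Cg_n$. We take $\lambda = \frac14 + r_0^2$ and pull back the eigenfunctions of $X_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:first}]
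  We first recall, for any $F$, where the positive eigenvalues of $X(\fa)$ come from. By Chevalley's
  theorem, there is an ideal $\fb \subset \fa$ such that each element of $E_F(\fb)$ is the square of an
  element of $E_F(\fa)$. Then $B_+^\times \cap U(\fb) \subset F^\times\Gamma(\fa)$, so a component of
  $Y(\fb)$ covers $X(\fa)$. Every eigenvalue of $X(\fa)$ is therefore an eigenvalue of $Y(\fb)$.

  One-dimensional automorphic representations only contribute locally constant functions on $Y(\fb)$. By
  Theorem~\ref{theo:JL}, any positive eigenvalue is thus the eigenvalue of an $\SO(2)$-fixed vector in the
  component at $v_0$ of a cuspidal representation of $\GL_2(\A_F)$. By \cite{KS} for $F = \Q$, and
  \cite{BB} in general, it is at least $\frac14 - (\frac{7}{64})^2 = \frac{975}{4096}$.

  Now let $F = \Q$. Such an eigenvalue is that of a Maass cusp form for a congruence subgroup of
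  $\SL_2(\Z)$, so Selberg's conjecture implies $\lambda_1(X_n) \geq \frac14$. By Theorem~\ref{theo:main},
  $\frac14$ is an eigenvalue of $X_n$, of multiplicity at least $c\,g_n^{2/3}/\log g_n$. All the claims
  follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:weyl}]
  Choose $j \in \Z$ with $|r_0 + j\delta_n - r| \leq \delta_n/2$, and let
  $\lambda = \frac14 + (r_0 + j\delta_n)^2$ and $m = m_{X_n}(\lambda)$. Since $r \geq 0$, the number
  $(\lambda - \frac14)^{1/2}$ is also within $\delta_n/2$ of $r$. The integral in the definition of $R$
  vanishes when $a = b$, so
  \[
    R(X_n,\lambda,\lambda) = \frac{m}{4\pi(g_n-1)} \geq \frac{c}{g_n^{1/3}\log g_n} \cdot
  \]
  Let $\varphi_1, \dots, \varphi_m$ be a real orthonormal basis of the eigenspace. The function
  $\sum_i \varphi_i^2$ has mean $m/(4\pi(g_n-1))$, so at some point $z$ it takes a value $M$ which is at
  least this large. The eigenfunction $\varphi = M^{-1/2} \sum_i \varphi_i(z)\varphi_i$ is normalized and
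  satisfies $\varphi(z) = M^{1/2}$.
\end{proof}

\end{document}
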